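\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\title{Zigzag Persistence Below Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Addendum}[equation]{Addendum}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Caution}[equation]{Caution}
\newtheorem{Algorithm}[equation]{Algorithm}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\lrmap}{\longleftrightarrow}
\newcommand{\low}{\operatorname{low}}
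\newcommand{\Low}{\operatorname{Low}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\begin{abstract}
The barcode of a zigzag of simplicial complexes with $m$ insertions and deletions is known to be computable in matrix multiplication time, at present $O(m^{9/4+\eps})$. We compute it over any field, by a randomised algorithm which never errs, in an expected $O(m^{131/61+\eps}) \subset O(m^{2.148})$ operations. In terms of the matrix multiplication exponent $\omega$, our exponent is $3-(\omega+1)/(\omega^2-\omega+1)$, which is less than $\omega$ whenever $\omega>2$. The bound is new for ordinary persistence as well. It rests on a formula for the inverse of a matrix which also lowers the exponent of sparse matrix inversion to $3-2/\omega$.
\end{abstract}

\maketitle

%------------------------------------------------------------------
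\section{Introduction}
\label{sec:intro}

\subsection{Overview}

This paper is about the cost of computing a zigzag barcode. The interval decomposition theorem of Carlsson and de~Silva \cite[Theorem~4.1]{CdS} gives the multiplicity of every interval in a zigzag module, and their algorithm evaluates these multiplicities by Gaussian elimination. Later work has made the elimination as fast as dense matrix multiplication. But the matrices which arise in topology are sparse, and we show that this can be exploited in the worst case.

Let $\omega \in (2,3]$ be any number such that $n \times n$ matrices over the field $\Ff$ can be multiplied in $O(n^\omega)$ operations. Every $\omega>9/4$ is now available over every field \cite{OAI,AvdBZ}. We write $\Ot$ to suppress logarithmic factors.

We have two main aims:
\begin{itemize}
\item
To compute the barcode of a simplicial zigzag with $m$ insertions and deletions, in all homological degrees, in expected time
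\[
\Ot(m^\theta), \qquad \theta = 3-\frac{\omega+1}{\omega^2-\omega+1}
\]
(Theorem~\ref{thm:main}). There is no restriction on the field or on the dimension of the complexes, and the answer is always correct.
\item
To obtain a polynomial saving over $m^\omega$ for zigzags of chain complexes whose boundaries have $\mu$ nonzero coefficients, throughout the range $\mu \leq m^{\omega-1-\eps}$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:maps}). This is the whole range in which Wiedemann's method \cite{Wi,KS} gives such a saving for a single Betti number.
\end{itemize}
There are two by-products:
\begin{itemize}
\item
An explicit interval decomposition of a simplicial zigzag, with representative cycles, in expected time $O(m^{2.18})$ (Addendum~\ref{add:explicit}).
\item
The inverse of an $n\times n$ matrix with $\Ot(n)$ nonzero entries, in expected time $\Ot(n^{3-2/\omega})$ (Corollary~\ref{cor:inverse}).
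\end{itemize}
Here are the barcode exponents for three methods of multiplying matrices.
\[
\begin{array}{l|ccc}
 & \text{classical} & \text{Strassen} & \text{best known} \\ \hline
\text{previous exponent } \omega & 3 & 2.808 & 9/4+\eps \\
\text{new exponent } \theta & 2.429 & 2.374 & 131/61+\eps < 2.148
\end{array}
\]
We do not reach the natural target, which is $\Ot(m^2)$; see the concluding remarks.

\subsection{The cost of a barcode}

The original persistence algorithm \cite{ELZ} takes cubic time. Carlsson, de~Silva and Morozov \cite{CdSM} matched this for zigzags of complexes. Milosavljevi\'c, Morozov and Skraba \cite{MMS} then reduced the cost to matrix multiplication time, for both ordinary and zigzag persistence. Dey and Hou \cite{DH} showed that a zigzag can be converted to an ordinary filtration of the same length, and representative cycles have since been obtained in matrix multiplication time \cite{MS,DHM}. As far as we know, $m^\omega$ has remained the best worst-case bound in terms of $m$; see the survey \cite[Section~7]{BBS}.

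Better bounds are known under extra hypotheses. Zigzags of graphs can be handled in near-linear time \cite{DHgraph}. The work closest in spirit to ours is that of Chen and Kerber \cite{CK}, who locate long bars using sparse rank computations. They pay for at least one rank computation per bar, so their method does not improve on $m^\omega$ when there are many bars. The same is true of its acceleration in \cite{CaK}. In the other direction, Edelsbrunner and Parsa \cite{EP} showed that the mod~2 Betti numbers of a 2-complex are as hard to compute as the rank of a sparse matrix, for which no subquadratic algorithm is known.

\subsection{Sparse linear algebra}

Our tools descend from the block Krylov methods of Wiedemann \cite{Wi} and Coppersmith \cite{Co}, and above all from Eberly, Giesbrecht, Giorgi, Storjohann and Villard \cite{EGGSV}. The latter factor the inverse of a sparse matrix into two Krylov matrices and the inverse of a block Hankel matrix, and so invert it in time $\Ot(n^{3-1/(\omega-1)})$. Casacuberta and Kyng \cite{CaK} improved this by rectangular matrix multiplication. Their exponent is the value of $3-\kappa$ at which an $n \times n^\kappa \times n$ product costs $n^{3-\kappa}$. It was $2.2131$ at the time, and is about $2.1465$ with the bounds of \cite{Uz,AvdBZ}. Giesbrecht \cite{Gi} has recently applied the method of \cite{EGGSV} to Schur complements, in order to compute Smith forms modulo $p^2$.

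Our main observation is that the \emph{inverse} of the block Hankel matrix can be replaced by a somewhat larger block Hankel matrix, the discrepancy being annihilated by the Krylov factor (Lemma~\ref{lem:hankel}). This removes the most expensive dense product from the calculation, and gives the exponent $19/9+\eps<2.112$ for inversion. It also makes a batch of columns of an inverse cheap enough that we can afford to start afresh for each batch of columns of a boundary matrix. The batching resembles the use of lookahead in dynamic matrix algorithms \cite{SM}.

\subsection{Organisation of the paper}

In Section~\ref{sec:zigzags} we express the barcode of a zigzag through the pivots of one sparse matrix. This is essentially known, and we include a direct proof which works over any field. In Section~\ref{sec:inverse} we prove the formula for the inverse and derive its algorithmic consequences. Section~\ref{sec:algorithm} contains the main theorem and the barcode algorithm. In Section~\ref{sec:further} we treat arbitrary maps, representative cycles and rational coefficients.

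%------------------------------------------------------------------
\section{From Zigzags to Pivots}
\label{sec:zigzags}

\subsection{Conventions}

We count arithmetic operations and zero tests in $\Ff$, together with operations on indices. Random field elements are drawn from a finite set $\Sigma$ of polynomial size. If $\Ff$ is too small, the randomised subroutines are run in an extension field of logarithmic degree. This costs only logarithmic factors, and the correct outputs of those subroutines are unique and defined over $\Ff$. An algorithm is \textbf{Las Vegas} if its output is always correct and only its running time is random. We use the Schwartz--Zippel lemma: a nonzero polynomial of degree $\delta$ vanishes at a random point with probability at most $\delta/|\Sigma|$.

For a nonzero vector $v$, let $\low(v)$ be the largest index at which $v$ is nonzero, and put $\low(0)=0$. For a subspace $W$, let
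\[
\Low(W)=\{\low(v) \mid 0 \neq v \in W\}.
\]
This set has $\dim W$ elements, and projection onto these coordinates is an isomorphism on $W$.

\begin{Definition}
Let $A$ be a matrix with columns $a_1,\dots,a_n$, and let $W_j$ be the span of the first $j$ of them. The \textbf{pivot function} of $A$ is
\[
\pi_A(j)=\min\{\low(v) \mid v \in a_j+W_{j-1}\}.
\]
\end{Definition}

Thus $\pi_A(j)=0$ if $a_j\in W_{j-1}$, and otherwise $\pi_A(j)$ is the unique element of $\Low(W_j)\setminus\Low(W_{j-1})$. For a filtered boundary matrix this is the persistence pairing. In computer algebra, up to reversal of the rows, it is called the rank profile matrix \cite{DPS}.

We take three standard facts from the literature.
\begin{itemize}
\item[(F1)]
Two $s\times s$ polynomial matrices of degree at most $\ell$ can be multiplied in $\Ot(\ell s^\omega)$ operations \cite{CaKa}. In particular, a Hankel matrix with at most $n$ rows and columns can be applied to a vector in $\Ot(n)$ operations.
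\item[(F2)]
If $\Gamma$ is an invertible block Hankel matrix with $\ell\times\ell$ blocks of size $s\times s$, then a linear system in $\Gamma$ with $s$ right-hand sides can be solved in $\Ot(\ell s^\omega)$ operations. See \cite[Appendix]{EGGSV}, which builds on \cite{LCC,GJV}.
\item[(F3)]
Given a matrix $S$ with $O(k)$ rows and columns, one can find in $\Ot(k^\omega)$ operations an upper unitriangular $Y$ such that the nonzero columns of $SY$ have distinct values of $\low$ \cite{MS,DPS}. Column $j$ of $SY$ then has $\low$ equal to $\pi_S(j)$.
\end{itemize}

\subsection{Cellwise zigzags}

\begin{Definition}
A \textbf{cellwise zigzag} of \textbf{length} $m$ is a diagram
\[
0=C_0 \lrmap C_1 \lrmap \dots \lrmap C_m=0
\]
of chain complexes over $\Ff$. Each complex has a homogeneous basis of \textbf{cells}. Step $r$, between $C_{r-1}$ and $C_r$, is the inclusion of a subcomplex in one direction or the other, and it inserts or deletes a single cell. The input lists the steps, with the degree and boundary of each inserted cell. The \textbf{weight} $\mu$ is $m$ plus the total number of nonzero coefficients in these boundaries.
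\end{Definition}

The \textbf{barcode} in degree $p$ is the multiset of intervals in the decomposition of the zigzag module $H_p(C_0) \leftrightarrow \dots \leftrightarrow H_p(C_m)$. As in \cite{CdS}, these are closed intervals of integers.

\begin{Example}
\label{ex:simplicial}
A \textbf{simplicial zigzag} is one in which the $C_r$ are the chain complexes of simplicial complexes. A $q$-simplex can be inserted only after all of its proper faces, so $2^{q+1}-1\leq m$. Hence $\mu=O(m\log m)$, whatever the dimensions.
\end{Example}

If the end complexes are not zero, we build up the first and dismantle the last, counting these steps in $m$. Steps involving several cells can be subdivided. In both cases the original barcode is recovered by restricting the intervals to the original indices.

\subsection{The coned complex}
\label{subsec:cone}

The following construction is the one used by Dey and Hou \cite{DH}, and goes back to extended persistence \cite{CEH,CdSM}.

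Regard a cell which is inserted again as a new cell. Then there are $m/2$ cells $\sigma$, each inserted at a step $a(\sigma)$ and deleted at a step $d(\sigma)$, and $\sigma\in C_r$ if and only if $a(\sigma)\leq r<d(\sigma)$. If $\sigma'$ occurs in $\partial\sigma$ then
\begin{equation}
\label{eq:faces}
a(\sigma')<a(\sigma)<d(\sigma)<d(\sigma').
\end{equation}
All the cells together span a chain complex $C$.

Enlarge $C$ to a complex $E$ by adjoining, for each $\sigma$, a generator $\widehat\sigma$ of degree $\deg\sigma+1$ with
\[
\partial\widehat\sigma=\sigma-\widehat{\partial\sigma},
\]
where the hat is extended linearly. Then $E$ is acyclic, since $\sigma\mapsto\widehat\sigma$, $\widehat\sigma\mapsto 0$ is a contracting homotopy. Order its basis $e_1,\dots,e_m$ by listing first the $\sigma$ in increasing order of $a(\sigma)$, and then the $\widehat\sigma$ in decreasing order of $d(\sigma)$. By \eqref{eq:faces}, the boundary matrix $\partial$ of $E$ is strictly upper triangular. It has at most $2\mu$ nonzero entries. Finally, put
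\[
t_j=\begin{cases} a(\sigma) & \text{if } e_j=\sigma,\\ d(\sigma) & \text{if } e_j=\widehat\sigma.\end{cases}
\]
Call $(i,j)$ a \textbf{pair} if $i=\pi_\partial(j)\neq 0$.

\begin{Proposition}
\label{prop:pairs}
The intervals of the barcodes of a cellwise zigzag correspond bijectively to the pairs. The pair $(i,j)$ gives the interval
\[
[\,\min(t_i,t_j),\ \max(t_i,t_j)-1\,]
\]
in degree $\deg e_i-1$ if $t_i>t_j$, and in degree $\deg e_j-1$ if $t_j>t_i$.
\end{Proposition}

\begin{proof}
For each pair $(i,j)$ choose $e_j'\in e_j+\Span(e_1,\dots,e_{j-1})$ with $\low(\partial e_j')=i$, and set $e_i'=\partial e_j'$. We may take $e_j'$ to be homogeneous: passing to its component in the degree of $e_j$ cannot increase $\low(\partial e_j')$, which was already minimal. Since $e_i'$ is a cycle with $\low(e_i')=i$, we have $\pi_\partial(i)=0$. So no index occurs in two pairs. As $E$ is acyclic, $\partial$ has rank $m/2$, and therefore every index occurs in a pair. We obtain a homogeneous basis $e_1',\dots,e_m'$ with $\low(e_j')=j$ for all $j$. It splits $E$, together with each of the subcomplexes $\Span(e_1,\dots,e_j)$, into the two-term complexes $e_j'\mapsto e_i'$.

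For $0\leq r\leq m$ define
\[
E_r^-=\Span\{\sigma \mid a(\sigma)\leq r\},\qquad
E_r^+=C+\Span\{\widehat\sigma \mid d(\sigma)>r\},\qquad
E_r=E_r^+/E_r^-.
\]
Both $E_r^-$ and $E_r^+$ are spanned by initial segments of the basis. So $E_r$ has the basis $\{e_j \mid t_j>r\}$, and equally the basis $\{e_j' \mid t_j>r\}$. An insertion at step $r$ gives a quotient map $E_{r-1}\to E_r$, and a deletion gives an inclusion $E_{r-1}\leftarrow E_r$.

The maps $\phi_r: C_r\to E_r$, $\sigma\mapsto\widehat\sigma$, are injective, anticommute with $\partial$, and commute with the maps of the two zigzags. The cokernel of $\phi_r$ has as basis the $\sigma$ and $\widehat\sigma$ with $a(\sigma)>r$, and is acyclic by the same homotopy as before. Hence $\phi$ induces an isomorphism of zigzag modules $H_p(C_\bullet)\cong H_{p+1}(E_\bullet)$.

The zigzag $E_\bullet$ is a direct sum over the pairs. At time $r$, the summand of $(i,j)$ is spanned by those of $e_i',e_j'$ whose value of $t$ exceeds $r$. It is acyclic unless $\min(t_i,t_j)\leq r<\max(t_i,t_j)$. For these $r$ it is spanned by the element with the larger value of $t$, and the maps between consecutive such times are identities.
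\end{proof}

\begin{Example}
Insert vertices $u,v$ and then an edge $\sigma$ joining them; then delete $\sigma,v,u$. The ordered basis is $u,v,\sigma,\widehat u,\widehat v,\widehat\sigma$, with $t=(1,2,3,6,5,4)$. The pairs are $(2,3)$, $(1,4)$, $(5,6)$. They give the intervals $[2,2]$, $[1,5]$, $[4,4]$, all in degree~$0$.
\end{Example}

%------------------------------------------------------------------
\section{Columns of a Sparse Inverse}
\label{sec:inverse}

The goal of this section is the following result. Its proof appears after three lemmas.

\begin{Theorem}
\label{thm:solve}
Let $1\leq s\leq n\leq\mu$. Let $A$ be an invertible matrix of order at most $n$, and let $R$ be a matrix with $k$ columns. Suppose that both have $O(\mu)$ nonzero entries. There is a Las Vegas algorithm which computes $A^{-1}R$ in expected time
\[
\Ot\left(n\mu+ns^{\omega-1}+\frac{nk\mu}{s}\right).
\]
\end{Theorem}

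\subsection{A Hankel formula for the inverse}

Let $n=\ell s$. Let $B$, $V$, $U$ be matrices of sizes $n\times n$, $n\times s$, $s\times n$. Form the square Krylov matrices
\[
K=\begin{bmatrix} V & BV & \cdots & B^{\ell-1}V\end{bmatrix},
\qquad
L=\begin{bmatrix} U\\ UB\\ \vdots\\ UB^{\ell-1}\end{bmatrix},
\]
and the block Hankel matrix $\Gamma=LBK=(UB^{i+j+1}V)_{0\leq i,j<\ell}$. Suppose that $\Gamma$ is invertible, so that $L$, $B$, $K$ are too. Define $s\times s$ matrices $D_a$ and $Q_b$ by $D_\ell=I$ and
\begin{equation}
\label{eq:DQ}
\Gamma\begin{bmatrix} D_0\\ \vdots\\ D_{\ell-1}\end{bmatrix}
=-\begin{bmatrix} UB^{\ell+1}V\\ \vdots\\ UB^{2\ell}V\end{bmatrix},
\qquad
\begin{bmatrix} Q_0&\cdots&Q_{\ell-1}\end{bmatrix}\Gamma
=\begin{bmatrix} 0&\cdots&0&I\end{bmatrix}.
\end{equation}
Write $D(x)=\sum_a D_ax^a$ and $Q(x)=\sum_b Q_bx^b$. Coefficients outside the stated ranges are zero.

\begin{Lemma}[Hankel formula]
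\label{lem:hankel}
Let $G(x)=D(x)Q(x)=\sum_{c=0}^{2\ell-1}G_cx^c$. Then
\begin{equation}
\label{eq:hankel}
B^{-1}=\sum_{i,j\geq 0}B^iV\,G_{i+j+1}\,UB^j.
\end{equation}
\end{Lemma}

\begin{proof}
Cancelling $LB$ from the first equation of \eqref{eq:DQ} gives
\begin{equation}
\label{eq:relation}
\sum_{a=0}^{\ell}B^aVD_a=0.
\end{equation}
Put $W=\sum_bQ_bUB^b$. Put $w_r=WB^{r+1}V$ for $r\geq0$, and $w_r=0$ for $r<0$. The second equation of \eqref{eq:DQ} says that $w_r=0$ for $r\leq\ell-2$ and that $w_{\ell-1}=I$.

Consider the sum $\sum_aw_{r+a}D_a$. It vanishes for $r\geq0$ by \eqref{eq:relation}. By the initial values, it equals $I$ for $r=-1$ and vanishes for $r\leq-2$. In other words, the series $w(x)=\sum_rw_rx^{-r-1}$ satisfies $w(x)D(x)=I$. These are square matrices over the field $\Ff((1/x))$, so also $D(x)w(x)=I$. That is,
\begin{equation}
\label{eq:dual}
\sum_aD_aw_{r+a}=\begin{cases} I&\text{if } r=-1,\\ 0&\text{otherwise.}\end{cases}
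\end{equation}

We claim that $B^{-1}$ is equal to
\[
X=\sum_{i,j\geq0}B^iV\,D_{i+j+1}\,WB^j.
\]
For $0\leq q<\ell$ we have
\[
XB^{q+1}V=\sum_{i\geq0}B^iV\sum_{a>i}D_a\,w_{a+q-i-1}.
\]
The terms with $a\leq i$ may be added to the inner sum, because for them the subscript of $w$ is at most $\ell-2$. By \eqref{eq:dual}, the inner sum is then $I$ for $i=q$ and zero otherwise. Thus $XB^{q+1}V=B^qV$. This says that $XBK=K$, which proves the claim.

Finally, the right-hand side of \eqref{eq:hankel} expands as
\[
\sum_{a,b}\ \sum_{j=0}^{a+b-1}B^{a+b-1-j}V\,D_aQ_b\,UB^j.
\]
In the terms with $j\geq b$, substitute $j=b+j'$ and sum over $b$. The result is $X$. The terms with $j<b$ occur for every $a$, and add up to
\[
\sum_b\sum_{j<b}B^{b-1-j}\Bigl(\sum_aB^aVD_a\Bigr)Q_bUB^j,
\]
which is zero by \eqref{eq:relation}.
\end{proof}

\begin{Remark}
The identity $B^{-1}=X$ is of a classical kind, related to the inversion formulae of \cite{LCC}. It is expensive to evaluate, because each $D_a$ must be multiplied by the dense $s\times n$ matrix $W$. The same obstacle appears in \cite{EGGSV,CaK} as the cost of applying or writing out $\Gamma^{-1}$. In \eqref{eq:hankel} the dense blocks $G_c$ meet only $U$ and $V$, and we shall arrange that these are coordinate projections.
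\end{Remark}

\subsection{Preconditioning}

We need $\Gamma$ to be invertible. The first lemma is a variant of the Toeplitz preconditioning of \cite{KS}. The second adapts the proof of \cite[Theorem~2.1]{EGGSV} to coordinate projections.

\begin{Lemma}
\label{lem:sketch}
Let $X$ be a $c\times N$ matrix of rank $c$, and let $T=(\tau_{i+j})_{0\leq i<N,\,0\leq j<c}$ be a Hankel matrix of indeterminates. Then $\det(XT)$ is a nonzero polynomial.
\end{Lemma}

\begin{proof}
Choose distinct $\gamma_1,\dots,\gamma_N$ in an extension field, and substitute $\tau_r=\sum_hz_h\gamma_h^r$ with new indeterminates $z_h$. Then $T=\Omega\,\diag(z)\,\Omega'$, where $\Omega$ is an invertible Vandermonde matrix and $\Omega'$ is an $N\times c$ Vandermonde matrix, all of whose maximal minors are nonzero. By the Cauchy--Binet formula, the coefficient of $\prod_{h\in J}z_h$ in $\det(XT)$ is the product of the maximal minors of $X\Omega$ and $\Omega'$ indexed by $J$. This is nonzero for some $J$, since $X\Omega$ has rank $c$.
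\end{proof}

\begin{Lemma}
\label{lem:precondition}
Let $A$ be invertible of order $n=\ell s$. Let $T$ be an $n\times n$ Hankel matrix of indeterminates, and let $\Lambda=\diag(\lambda_1I_s,\dots,\lambda_\ell I_s)$ with further indeterminates $\lambda_i$. Put $B=\Lambda AT$, let $V$ consist of the first $s$ columns of the identity, and let $U=V^\Tr$. Then $\det\Gamma$ is a nonzero polynomial of degree at most $2n\ell$.
\end{Lemma}

\begin{proof}
Put $A'=AT$. By Lemma~\ref{lem:sketch}, every minor of $A'$ on consecutive columns is nonzero. In particular $\det B\neq0$. We number rows and columns by blocks of size $s$.

Let $K_q=[\,V\ \cdots\ B^{q-1}V\,]$, and let $f_q$ be the determinant of its top $q$ block rows. We show by induction that $f_q$ remains nonzero when $\lambda_{q+1},\dots,\lambda_\ell$ are set to zero. Certainly $f_1=1$. Since $K_{q+1}=[\,V\ \ \Lambda A'K_q\,]$, we have
\[
f_{q+1}=(\lambda_2\cdots\lambda_{q+1})^s\,g,
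\]
where $g$ is the determinant of block rows $2,\dots,q+1$ of $A'K_q$. If $\lambda_{q+1}=\dots=\lambda_\ell=0$, then $K_q$ vanishes below its top $q$ block rows. So $g$ specialises to the product of the specialised $f_q$ and the minor of $A'$ on block rows $2,\dots,q+1$ and block columns $1,\dots,q$. Both are nonzero. A fortiori $g$ is nonzero when only $\lambda_{q+2},\dots,\lambda_\ell$ are set to zero, and the induction is complete. Thus $\det K=f_\ell\neq0$.

Next, $\Lambda(B^\Tr)^iV=\lambda_1(\Lambda A'^\Tr)^iV$. So $\Lambda L^\Tr$ is $\lambda_1$ times the Krylov matrix of $\Lambda A'^\Tr$ and $V$. The minors used above have consecutive rows as well as consecutive columns, so the same argument applies to $A'^\Tr$, and $\det L\neq0$.

The entries in block $(i,j)$ of $\Gamma$ have degree at most $2(i+j+1)$. Hence $\det\Gamma$ has degree at most $2s\ell(\ell-1)+2n=2n\ell$.
\end{proof}

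\subsection{Two Horner passes}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Pad $A$ with an identity block, and $R$ with zero rows, so that the order is $\ell s$ with $\ell=\lceil n/s\rceil$. This at most doubles $n$, so we may assume that $n=\ell s$. Choose the entries of $T$ and $\Lambda$ at random from a set of size at least $4n^2$. By Lemma~\ref{lem:precondition}, $\Gamma$ is invertible with probability at least $1/2$, and in that event $A^{-1}=TB^{-1}\Lambda$. By (F1), a row or column vector can be multiplied by $B$ in time $\Ot(\mu)$. We proceed in four steps.

(1) Compute $UB^iV$ for $i\leq2\ell$, by applying $B$ repeatedly to an $n\times s$ matrix. This costs $\Ot(\ell s\mu)=\Ot(n\mu)$.

(2) Solve \eqref{eq:DQ} by (F2), noting that $\Gamma^\Tr$ is also block Hankel, and form $G=DQ$ by (F1). This costs $\Ot(\ell s^\omega)=\Ot(ns^{\omega-1})$.

(3) Compute the $s\times n$ matrices $M_i=\sum_{j\geq0}G_{i+j+1}UB^j$ by the recursion
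\[
M_{2\ell-1}=0,\qquad M_i=G_{i+1}U+M_{i+1}B,
\]
and form the products $M_i\Lambda R$. Here $G_{i+1}U$ is just $G_{i+1}$ padded with zeros, and $\Lambda R$ has $O(\mu)$ nonzero entries. So each $i$ costs $\Ot(s\mu)$, for a total of $\Ot(n\mu)$.

(4) Compute the $n\times k$ matrices
\[
Z_{2\ell-1}=0,\qquad Z_i=V(M_i\Lambda R)+BZ_{i+1}.
\]
Multiplication by $V$ is again padding with zeros, so this costs $\Ot(\ell k\mu)$. By Lemma~\ref{lem:hankel},
\[
Z_0=\sum_iB^iVM_i\Lambda R=B^{-1}\Lambda R.
\]

Return $TZ_0$ if $A(TZ_0)=R$; the test costs $\Ot(k\mu)$. If the test fails, or if step (2) breaks down or exceeds its time bound, begin again with new random choices. The expected number of attempts is at most two.
\end{proof}

\begin{Corollary}
\label{cor:inverse}
An invertible $n\times n$ matrix with $\Ot(n)$ nonzero entries can be inverted by a Las Vegas algorithm in expected time $\Ot(n^{3-2/\omega})$.
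\end{Corollary}

\begin{proof}
Take $R=I$, $k=n$ and $s=\lceil n^{2/\omega}\rceil$.
\end{proof}

%------------------------------------------------------------------
\section{The Barcode Algorithm}
\label{sec:algorithm}

\subsection{The main theorem}

Put
\[
\eta=\frac{(\omega-1)^2}{\omega^2-\omega+1}.
\]

\begin{Theorem}[Barcodes]
\label{thm:main}
Let $\Ff$ be any field. There is a Las Vegas algorithm which computes the barcodes, in all degrees, of a cellwise zigzag of length $m$ and weight $\mu\leq m^{\omega-1}$ in expected time
\[
\Ot\left(m^\omega\left(\frac{\mu}{m^{\omega-1}}\right)^{\eta}\right).
\]
For a simplicial zigzag the expected time is $\Ot(m^\theta)$, where $\theta=3-(\omega+1)/(\omega^2-\omega+1)$. In particular it is $O(m^{131/61+\eps})$ for every $\eps>0$.
\end{Theorem}

For $\mu>m^{\omega-1}$ one uses the dense algorithm (F3); the two bounds agree at the threshold. By Proposition~\ref{prop:pairs}, what we need is a statement about matrices.

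\begin{Theorem}[Pivots]
\label{thm:pivots}
Let $n\leq\mu\leq n^{\omega-1}$, and let $A$ be an $n\times n$ matrix with $O(\mu)$ nonzero entries. There is a Las Vegas algorithm which computes $\pi_A$ in expected time $\Ot(n^\omega(\mu/n^{\omega-1})^\eta)$.
\end{Theorem}

The plan is to process the columns from left to right, $k$ at a time. Ordinary elimination stores the reduced columns, which become dense. We store only their pivot positions. Each new batch is reduced against the \emph{original} sparse columns, by Theorem~\ref{thm:solve}.

\subsection{Locating the pivot rows}

A reduced batch is a tall dense matrix, and even dense elimination on it would be too slow. So we first guess which rows hold its pivots. Bounds of the following kind are due to Storjohann and Yang \cite{SY}; see also \cite{DPS}. We give a short proof.

\begin{Lemma}
\label{lem:guess}
Given an $N\times k$ matrix $S$ of rank $k$, one can compute in time $\Ot(Nk+k^\omega)$ a random set of rows which equals $\Low(\Img S)$ with probability at least $1/2$.
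\end{Lemma}

\begin{proof}
Add zero rows so that $N$ is a power of two, and write $P=\Low(\Img S)$. The vectors of $\Img S$ which vanish in positions $i,\dots,N$ form a space of dimension $|P\cap[1,i-1]|$. So rows $i,\dots,N$ of $S$ have rank $|P\cap[i,N]|$. Thus the rows in an interval $J$ contribute exactly $c_J=|P\cap J|$ dimensions modulo the rows below $J$.

We maintain the list of dyadic intervals $J$ of a given length with $c_J>0$, together with the numbers $c_J$. Initially $J=[1,N]$ and $c_J=k$. In each round, cut every listed interval $J$ in two. For each half $J'$, multiply the rows of $S$ in $J'$ on the left by a random $c_J\times|J'|$ Hankel matrix. Stack the results in their original order, to obtain a $2k\times k$ matrix $S'$.

Modulo the rows of $S$ below $J'$, the rows in $J'$ have rank $c_{J'}\leq c_J$. By the transpose of Lemma~\ref{lem:sketch}, already the first $c_{J'}$ of the new rows have this rank, except with probability at most $c_{J'}/|\Sigma|$. Suppose that no exception occurs. Unlisted intervals contribute nothing to the span. So by induction from the bottom, the blocks of $S'$ from $J'$ downwards span the same space as the rows of $S$ from $J'$ downwards. We can therefore read off all the $c_{J'}$ from $\Low(\Img S')$, which is given by (F3). If the resulting numbers exceed the lengths of their intervals, or do not add up to the $c_J$, we stop and return the empty set.

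Since $c_J\leq|J|$, a round costs $\Ot(Nk+k^\omega)$ by (F1) and (F3). After $\log_2N$ rounds the intervals are the elements of $P$. The probability of any exception is at most $k\log_2N/|\Sigma|$, which is at most $1/2$ for a suitable $\Sigma$.
\end{proof}

\subsection{The algorithm}

It is convenient to have independent columns, so let
\[
\bar A=\begin{bmatrix} I\\ A\end{bmatrix}.
\]
Directly from the definition, $\pi_{\bar A}(j)=n+\pi_A(j)$ if $\pi_A(j)\neq0$, and $\pi_{\bar A}(j)\leq n$ otherwise. Let $\bar A_h$ consist of the first $h$ columns of $\bar A$, and let $W_h$ be their span. For a matrix $M$ and a set of rows $P$, let $M[P]$ be the submatrix on those rows.

\begin{Algorithm}
\label{alg:main}
Fix integers $1\leq s\leq k\leq n$. All calls to Theorem~\ref{thm:solve} use the parameter $s$.

\medskip
\textbf{Initialisation}: $h=0$ and $P=\emptyset$.

\medskip
\textbf{Iterative step} (while $h<n$): let $h'=\min(h+k,n)$, and let $R$ consist of columns $h+1,\dots,h'$ of $\bar A$.
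\begin{itemize}
\item[(1)]
\emph{Reduce.} Using Theorem~\ref{thm:solve}, compute
\[
S=R-\bar A_h\,\bigl(\bar A_h[P]\bigr)^{-1}R[P].
\]
(If $h=0$ then $S=R$.)
\item[(2)]
\emph{Guess.} Apply Lemma~\ref{lem:guess} to $S$, obtaining a set $P'$. Repeat until $S[P']$ is square and invertible.
\item[(3)]
\emph{Certify.} Put $P^+=P\cup P'$. Using Theorem~\ref{thm:solve} once, compute for all $p\in P'$ the vectors
\[
z_p=\bar A_{h'}\,\bigl(\bar A_{h'}[P^+]\bigr)^{-1}u_p,
\]
where $u_p\in\Ff^{P^+}$ is the unit vector at $p$. If $\low(z_p)\neq p$ for some $p$, return to (2).
\item[(4)]
\emph{Pair.} Apply (F3) to $S[P']$, retaining the original row numbers. Output its pivots as $\pi_{\bar A}(h+1),\dots,\pi_{\bar A}(h')$. Replace $(h,P)$ by $(h',P^+)$.
\end{itemize}
\end{Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:pivots}]
We show that $P=\Low(W_h)$ at the start of each iteration, and that the output is correct whatever the random choices.

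Assuming $P=\Low(W_h)$, the matrix $\bar A_h[P]$ is invertible, so step (1) is legitimate. Let $S_j$ be the span of the first $j$ columns of $S$. Then $W_{h+j}=W_h\oplus S_j$. The matrix $S$ vanishes on the rows $P$, so $\Low(S_j)$ is disjoint from $P$. Counting dimensions,
\begin{equation}
\label{eq:split}
\Low(W_{h+j})=P\sqcup\Low(S_j).
\end{equation}
In particular $\pi_{\bar A}(h+j)=\pi_S(j)$.

If $S[P']$ is invertible then $P'$ is disjoint from $P$. Column operations make $\bar A_{h'}[P^+]$ block triangular, with diagonal blocks $\bar A_h[P]$ and $S[P']$. So it is invertible, and step (3) is legitimate.

We claim that $P'$ passes the tests in (2) and (3) if and only if $P'=\Low(\Img S)$. Suppose it passes. The $z_p$ lie in $W_{h'}$, so $P'\subseteq\Low(W_{h'})\setminus P$. By \eqref{eq:split} and a count, $P'=\Low(\Img S)$. Conversely, suppose that $P'=\Low(\Img S)$. Then $S[P']$ is invertible and $P^+=\Low(W_{h'})$. So $\low(z_p)$ belongs to $P^+$. But $p$ is the only position in $P^+$ at which $z_p$ is nonzero, and hence $\low(z_p)=p$. This proves the claim.

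Thus step (4) is reached with $P'=\Low(\Img S)$. Deleting the other rows does not change $\low(v)$ for any $v\in\Img S$. So $S[P']$ has the same pivots as $S$, the output is correct, and $P^+=\Low(W_{h'})$.

Now we count operations. By Lemma~\ref{lem:guess}, an iteration makes at most two guesses on average. The matrices passed to Theorem~\ref{thm:solve} have order at most $n$ and $O(\mu)$ nonzero entries, and so do not grow denser as the algorithm proceeds. The right-hand sides have at most $k$ columns and $O(\mu)$ nonzero entries. The multiplications by $\bar A_h$ and $\bar A_{h'}$ cost $O(k\mu)$. An iteration therefore has expected cost
\[
\Ot\left(n\mu+ns^{\omega-1}+\frac{nk\mu}{s}+k^\omega\right).
\]
There are $\lceil n/k\rceil$ iterations. Since $s\leq k$, the first term is dominated by the third, and the total is
\begin{equation}
\label{eq:cost}
\Ot\left(\frac{n^2s^{\omega-1}}{k}+\frac{n^2\mu}{s}+nk^{\omega-1}\right).
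\end{equation}

Write $c=\omega^2-\omega+1$ and $\nu=n^{\omega-1}/\mu$, so that $1\leq\nu\leq n$. Choose
\[
s=\bigl\lceil n\,\nu^{-\omega/c}\bigr\rceil,\qquad
k=\bigl\lceil n\,\nu^{-(\omega-1)/c}\bigr\rceil.
\]
Since $\omega<c$, the quantities being rounded are at least $1$, and $s\leq k\leq n$. Up to constants, the three terms of \eqref{eq:cost} are $n^\omega$ times $\nu$ raised to the powers
\[
-\frac{\omega(\omega-1)}{c}+\frac{\omega-1}{c},\qquad
-1+\frac{\omega}{c},\qquad
-\frac{(\omega-1)^2}{c}.
\]
Each of these equals $-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Build the boundary matrix of the coned complex, apply Theorem~\ref{thm:pivots}, and read off the intervals by Proposition~\ref{prop:pairs}. The first and last steps cost $\Ot(\mu)$.

For a simplicial zigzag, $\mu=O(m\log m)$ by Example~\ref{ex:simplicial}. The exponent is then $\omega-(\omega-2)\eta=\theta$. As $\omega$ decreases to $9/4$, $\eta$ tends to $25/61$ and $\theta$ tends to $131/61$.
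\end{proof}

%------------------------------------------------------------------
\section{Further Consequences}
\label{sec:further}

\subsection{Arbitrary maps}

The concrete algorithm of \cite[Section~4.3]{CdS} takes as input a zigzag module described by matrices. This is the case of the next result in which every complex is concentrated in degree zero.

\begin{Corollary}
\label{cor:maps}
Let $X_1\leftrightarrow\dots\leftrightarrow X_n$ be a zigzag of nonzero based chain complexes and arbitrary chain maps. Let $m=\sum_i\dim X_i$, and suppose that the differentials and maps have $O(\mu)$ nonzero entries in total, where $m\leq\mu\leq m^{\omega-1}$. Then its barcodes can be computed within the first bound of Theorem~\ref{thm:main}.
\end{Corollary}

\begin{proof}
For each map $f:X\to Y$ in the zigzag, form the mapping cylinder $X\oplus\widehat X\oplus Y$, with $\partial\widehat x=x-f(x)-\widehat{\partial x}$. It contains $X$ and $Y$ as subcomplexes. The inclusion of $Y$ is a quasi-isomorphism, and under the resulting identification the inclusion of $X$ induces $f_*$.

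Replace $f$ by these two inclusions, and subdivide them into single insertions and deletions. After padding the ends, we have a cellwise zigzag of length between $2m$ and $6m$ and of weight $O(\mu)$. We find its barcodes by Theorem~\ref{thm:pivots} and Proposition~\ref{prop:pairs}. Every interval contains either both or neither of the indices of a cylinder and of its target $Y$, because the composite map between them is an isomorphism on homology. So restricting the intervals to the indices of the $X_i$ gives an interval decomposition of the original modules.
\end{proof}

\begin{Caution}
Our bounds are in terms of the total size $m$. For a very long zigzag of very small spaces, the left-to-right algorithms of \cite{CdS,CdSM} are faster, since their cost per step depends only on the size of the current space.
\end{Caution}

\subsection{Explicit decompositions}

For a little more work we obtain the interval summands themselves. The passage from a reduced basis to zigzag representatives is the subject of \cite{DHM}; we give the formula in our notation.

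\begin{Addendum}
\label{add:explicit}
For a simplicial zigzag of length $m$, a basis $e_1',\dots,e_m'$ as in the proof of Proposition~\ref{prop:pairs} can be computed by a Las Vegas algorithm in expected time $O(m^{2.18})$.

Given a pair $(i,j)$, let $e'$ be whichever of $e_i',e_j'$ has the larger value of $t$, and write $e'=u+\widehat w$ with $u,w\in C$. Let $u_r$ be the part of $u$ supported on cells with $a(\sigma)>r$. For $r$ in the interval of the pair, the chain
\[
c_r=w+\partial u_r
\]
is a cycle of $C_r$, and can be evaluated in time $\Ot(m)$. The classes $[c_r]$ span an interval submodule, and the homology of the zigzag is the direct sum of these submodules.
\end{Addendum}

\begin{proof}
Run Algorithm~\ref{alg:main} with $A=\partial$ and $n=m$. Step (4) provides an upper unitriangular matrix $Y$, and we also form $SY$. Column $q$ of $SY$ is $\bar Ay$ for some $y\in e_{h+q}+\Span(e_1,\dots,e_{h+q-1})$, and its $\low$ is $\pi_{\bar A}(h+q)$. Its top half is $y$ itself. So whenever $\pi_\partial(h+q)\neq0$, we can take $e'_{h+q}$ to be the appropriate homogeneous component of $y$. The other basis vectors are the boundaries of these, and cost $O(m\mu)$ altogether.

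The extra work is one $2m\times k\times k$ product per iteration. For $k=\lceil m^\rho\rceil$ this costs $O(m^{(1+\rho/2)^2+\eps})$ over every field, by the rectangular bound of \cite{AvdBZ}, which follows \cite{Uz}. The total over all iterations is $O(m^{2+\rho^2/4+\eps})$. Take $\rho=0.847$ and $s=\lceil m^{0.821}\rceil$. Then $2+\rho^2/4<2.1794$. At $\omega=9/4$ the three terms of \eqref{eq:cost} have exponents $2.17925$, $2.179$ and $2.05875$. So the cost is $O(m^{2.18})$ once $\omega$ is close enough to $9/4$.

Now let $r$ lie in the interval of the pair, so that $e'\in E_r^+$ and $e'$ is a cycle of $E_r$. The first condition says that $w$ is supported on cells with $d(\sigma)>r$. By \eqref{eq:faces} the same holds for $\partial u_r$, and hence for $c_r$. The second condition says that
\[
\partial u+w-\widehat{\partial w}\in E_r^-.
\]
Therefore $\partial w=0$. Since $\partial(u-u_r)\in E_r^-$, it also follows that $c_r\in E_r^-$. So $c_r$ is a cycle of $C_r$. In $E_r$ we have
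\[
\phi_r(c_r)=\widehat w+\widehat{\partial u_r}=\widehat w+u_r-\partial\widehat{u_r}=e'-\partial\widehat{u_r},
\]
with $\widehat{u_r}\in E_r^+$. Thus $\phi$ carries the classes $[c_r]$ to the generators of the summand of the pair $(i,j)$ in Proposition~\ref{prop:pairs}.
\end{proof}

\subsection{Rational coefficients}

Over a fixed finite field, our operation counts are bit complexities, up to logarithmic factors. Over $\mathbb{Q}$ they are not, but the usual remedy applies.

\begin{Corollary}
The rational barcodes of a simplicial zigzag of length $m$ can be computed in an expected $O(m^{131/61+\eps})$ bit operations, with error probability $o(1)$.
\end{Corollary}

\begin{proof}
Take $A=\partial$ over $\mathbb{Q}$, and let $P_h=\Low(W_h)$. Suppose that a prime $p$ divides none of the $m$ nonzero integers $\det\bar A_h[P_h]$. Then the matrices $\bar A_h(\bar A_h[P_h])^{-1}$ can be reduced modulo $p$. Their columns end in a $1$ at the positions $P_h$, so the pivots of $\bar A$ modulo $p$ are the rational ones. By Hadamard's inequality, only $\Ot(m^2)$ primes are excluded. A fixed bilinear multiplication scheme over $\mathbb{Q}$ excludes finitely many more. So it suffices to apply Theorem~\ref{thm:main} modulo a random prime between $m^3$ and $2m^3$.
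\end{proof}

%------------------------------------------------------------------
\section*{Concluding Remarks}

We have shown that matrix multiplication time is not the true worst-case cost of persistence, ordinary or zigzag, unless matrices can be multiplied in essentially quadratic time.

The statement one would most like is that a simplicial barcode can be computed in time $\Ot(m^2)$, which is the Monte Carlo cost of one Betti number. We have neither proved nor disproved this. The three terms of \eqref{eq:cost} come from the Hankel systems, the second Horner pass, and the dense elimination within a batch. They are equal at our choice of parameters, so no other choice improves the exponent. The Hankel system is solved from the beginning for every batch, and we do not know how to update it more cheaply. A near-quadratic bound for the explicit decomposition would seem to call for further progress on sparse inversion, where Corollary~\ref{cor:inverse} stops at $19/9$.

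Two other questions remain. We do not know whether the randomness can be removed. And we have made no experiments: the worst cases addressed here are far from those on which the standard reduction is usually run, and we make no claim about practical speed.

%------------------------------------------------------------------
\end{document}
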